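\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{stmaryrd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\QQl}{\overline{\mathbb Q}_\ell}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sT}{{\mathcal T}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\End}{End}
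\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Pencils in positive characteristic]{Pencils and the first cohomology of \'etale covers in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14G17, 14F20, 14F35, 14D06}

\begin{abstract}
We prove the fibration theorems of Castelnuovo--de Franchis, Siu--Beauville, Beauville and Gromov for smooth projective varieties in positive characteristic. In particular, in an arbitrary tower of \'etale Galois covers the first Betti number grows sublinearly, unless the tower comes from a curve. The main step is a superlinear lower bound for the rank of the cup-product on $H^1$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
On a compact K\"ahler manifold, an unusually large first cohomology group is explained by a map onto a curve. Theorems of this kind are proved with holomorphic one-forms, harmonic maps or $L^2$-methods, none of which reaches $\ell$-adic cohomology in positive characteristic. We show that four such theorems nevertheless hold there. Our starting point is the work of Esnault and Kerz~\cite{EK21} on rank one local systems. Our aim is to pass from the abelian pro-$\ell$ covers which it governs to arbitrary \'etale covers. We state the four theorems first, and then, in Section~\ref{ss:main}, the inequality on which three of them rest.

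Throughout, $X$ is a connected smooth projective variety of dimension $d$ over an algebraically closed field $F$ of characteristic $p>0$. We fix a prime $\ell\ne p$, omit Tate twists, and write $H^i(X)=H^i(X,\QQl)$ and $b_i(X)=\dim H^i(X)$. A \emph{pencil} is a morphism $f\colon X\to B$ onto a smooth projective curve with $f_*\sO_X=\sO_B$, taken up to isomorphism of $B$. Its \emph{genus} is $g(B)$. We let $g(X)$ be the largest genus of a pencil on $X$, and $g(X)=0$ if there is no pencil.

\subsection{Isotropic subspaces}

The first theorem says that pencils of genus at least two can be read off from the cohomology ring.

\begin{thm}[Castelnuovo--de Franchis]\label{thm:cdf}
Let $U\subset H^1(X)$ be a subspace of dimension at least two on which the cup-product vanishes. Then there is a unique pencil $f\colon X\to B$ with $U\subset f^*H^1(B)$. Its genus is at least $\dim U$.
\end{thm}

\begin{rmk}
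Over $\C$ this is Catanese's isotropic subspace theorem~\cite{Cat91}. It is deduced by Hodge theory from the theorem of Castelnuovo and de Franchis on one-forms with vanishing wedge product~\cite{Cas05,dF05}. In characteristic $p$ global one-forms need not even be closed~\cite{Mum61}, and we know of no earlier version of the theorem.
\end{rmk}

\subsection{Towers}\label{ss:towers}

Let
\[
\cdots\to X_{n+1}\to X_n\to\cdots\to X_0=X
\]
be a tower of connected finite \'etale Galois covers of $X$ whose degrees $N_n$ tend to infinity. Put $G_n=\Gal(X_n/X)$ and $G=\varprojlim G_n$. We make no assumption on $G$, and $p$ may divide $N_n$.

For a pencil $f\colon X\to B$ let $X_n\to B_n\to B$ be the Stein factorization. We say that the tower is \emph{induced by $f$ from level $n$ on} if for all $m\ge n$ the map $B_m\to B_n$ is \'etale and $X_m=X_n\times_{B_n}B_m$.

\begin{thm}[Gromov's alternative]\label{thm:tower}
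The limit
\[
\beta=\lim_{n\to\infty} b_1(X_n)/N_n
\]
exists and is rational. It is positive if and only if the tower is induced by a pencil from some level $n$ on, with $g(B_n)\ge2$. In that case $\beta=(2g(B_n)-2)/N_n$ and $b_1(X_m)=\beta N_m+O(1)$, and if $G$ is torsion free one can take $n=0$.
\end{thm}

This is a generic vanishing theorem in degree one for non-abelian covers. For surfaces it determines the growth of all Betti numbers, since $b_3=b_1$ and the Euler characteristic $e$ is multiplicative. In particular we get the following case of the analog of Singer's conjecture.

\begin{cor}
Let $X$ be a surface. Assume that each pencil on $X$ has a fibre whose fundamental group has infinite image in $G$. Then $b_i(X_n)/N_n$ tends to $0$ for $i\ne2$, and to $e(X)$ for $i=2$.
\end{cor}

Another consequence concerns the \'etale fundamental group.

\begin{thm}[Siu--Beauville]\label{thm:sb}
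Let $\lambda$ be any prime, possibly $p$. Let $G$ be a torsion free pro-$\lambda$ group which has a presentation with $k$ generators and at most $k-2$ relations. Then every continuous surjection $\pi_1(X)\to G$ factors through $f_*\colon\pi_1(X)\to\pi_1(B)$ for a pencil $f$ of genus at least two.

For $k\ge2$, the group $\pi_1(X)$ has a free pro-$\ell$ quotient of rank $k$ if and only if $g(X)\ge k$. It has a free pro-$p$ quotient of rank $k$ if and only if $X$ has a pencil whose base has $p$-rank at least $k$.
\end{thm}

\begin{rmk}
Over $\C$, L\"uck's theorem~\cite{Luc94} identifies $\beta$ with an $L^2$-Betti number, and Theorem~\ref{thm:tower} corresponds to the theorem of Gromov~\cite{Gro89}, see also~\cite{ABR92}. The complex model for Theorem~\ref{thm:sb} is due to Siu~\cite{Siu87} and Beauville~\cite[Appendix]{Cat91}.

In characteristic $p$, generic vanishing is known for towers coming from abelian varieties, see \cite[Thm.~1.5]{EK21}, \cite{RS26} and the references there. Restrictions of a different nature on $\pi_1(X)$ are proved in~\cite{Pri09,Ara15}. For a general tower we are not aware of an earlier proof even of the existence of $\beta$. Our method is specific to degree one: for $d\ge3$ it gives no vanishing in the degrees $2,\dots,d-1$.
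\end{rmk}

\subsection{The jumping locus}

Let $\Char(X)=\Hom_{\rm cont}(\pi_1(X),\QQl^\times)$, and let $\sL_\chi$ be the rank one local system attached to $\chi\in\Char(X)$. Put
\[
\Sigma=\{\chi\in\Char(X)\mid H^1(X,\sL_\chi)\ne0\}.
\]

\begin{thm}[Beauville]\label{thm:jump}
The set $\Sigma$ is the union of finitely many torsion characters and of finitely many cosets $s\cdot f^*\Char(B)$, where $s$ is torsion and $f\colon X\to B$ is a pencil.
\end{thm}

\begin{rmk}
Over $\C$ this is due to Green--Lazarsfeld, Beauville and Simpson \cite{GL91,Bea92,Sim93}. In characteristic $p$, Esnault and Kerz~\cite[Thm.~1.3]{EK21} describe $\Sigma$, and the jumping loci in all degrees, inside one deformation space at a time, in terms of formal Lie subgroups. Theorem~\ref{thm:jump} shows that in degree one these subgroups come from curves. It also treats the infinitely many deformation spaces at once, including those of characters of $p$-power order.
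\end{rmk}

\subsection{Main Theorem}\label{ss:main}

Let $r(X)\le b_2(X)$ be the rank of the cup-product $\bigwedge^2H^1(X)\to H^2(X)$.

\begin{thm}[Main Theorem]\label{thm:main}
There is an absolute constant $c>0$ such that for every $X$ with $b_1(X)>0$
\[
r(X)\ \ge\ c\,\big(b_1(X)-2g(X)\big)\,\big(\log b_1(X)\big)^{1/9}.
\]
\end{thm}

The classical inequality of Castelnuovo and de Franchis is a linear bound of this type. A linear bound cannot give Theorem~\ref{thm:tower}, because $b_2$ may grow linearly in the degree of a cover. Any superlinear bound does give it. Theorem~\ref{thm:jump} needs a gain of more than $\log\log b_1$. We do not expect the factor $(\log b_1)^{1/9}$ to be optimal.

\medskip

We outline the proofs. Theorem~\ref{thm:cdf} comes first, in Section~\ref{sec:cdf}. By~\cite{Pri09} and~\cite{EK21}, a vanishing cup-product produces an abelian $\ell$-adic tower in which $b_1$ grows linearly. If this tower did not come from a curve, the Tate conjecture for abelian varieties would produce curves on $X_n$ which carry all of $H^1(X_n)$ but have too small a genus.

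For the Main Theorem we specialize to a finite field and split $H^1(X)$ into Frobenius eigenspaces. An eigenspace $V$ of large dimension is governed by divisor classes, so the Hodge index theorem applies to it. A trace inequality, proved in Section~\ref{sec:herm}, then gives $\dim(V\cup V)\ge(\dim V)^{3/2}/6$. If instead most eigenspaces are small and $r(X)$ is comparable to $b_1(X)$, the eigenvalues have a small product set. By Freiman's lemma they generate a group of small rank, and such a group contains only few Weil numbers which can occur with small multiplicity. This is carried out in Section~\ref{sec:main}. The applications are deduced in Section~\ref{sec:appl}.

\section{Pencils}\label{sec:pencils}

\noindent
This section contains elementary preliminaries. All our statements are immediate for curves, so from now on $d\ge2$.

\subsection{Basics}

Fix a very ample class $\eta$ and put $(x,y)=\int_X x\,y\,\eta^{d-2}$ for $x,y\in H^2(X)$. We choose an isomorphism $\QQl\cong\C$. Then $\sN=\NS(X)\otimes\R$ is a real subspace of $H^2(X)$, and $\sN\otimes\C$ injects into $H^2(X)$. By the Hodge index theorem the form has signature $(1,\dim\sN-1)$ on $\sN$. The cone
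\[
\sC=\{x\in\sN\mid (x,x)\ge0,\ (x,\eta)\ge0\}
\]
contains the nef classes, and for non-zero $x,y\in\sC$
\begin{equation}\label{eq:hodge}
(x,y)\ge0,\ \text{ with equality only if $x,y$ are proportional and isotropic.}
\end{equation}
We identify $H^1(X)$ with $H^1(\Alb X)$.

\begin{lem}\label{lem:curve}
Let $\tilde C$ be the normalization of an integral curve $C\subset X$, and let $A_C\subset\Alb X$ be the image of its Jacobian. Then $H^1(\Alb X/A_C)$ is both the kernel of $H^1(X)\to H^1(\tilde C)$ and the radical of the form $(a,b)\mapsto\int_{\tilde C}a\cup b$ on $H^1(X)$.
\end{lem}

\begin{proof}
The restriction map factors as $H^1(\Alb X)\twoheadrightarrow H^1(A_C)\hookrightarrow H^1(\tilde C)$. Its image is the Tate space of an abelian subvariety of ${\rm Pic}^0(\tilde C)$. The principal polarization restricts to a polarization of this subvariety, so the Weil pairing is non-degenerate on the image.
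\end{proof}

For a pencil $f\colon X\to B$ we write $U_f=f^*H^1(B)$, and $\phi_f\in\sC$ for the class of a fibre. We have $(\phi_f,\eta)>0$ and $\phi_f\cup U_f=0$. The first of these implies that $f^*$ is injective on $H^1(B)$. A curve is contracted by $f$ precisely when $\phi_f$ has degree zero on it, so $f$ is determined by the ray of $\phi_f$.

\begin{lem}\label{lem:pencil}
Let $f\colon X\to B$ be a pencil of genus $g\ge1$.
\begin{itemize}
\item[(1)] $r(X)\ge 2g\,(b_1(X)-2g)$.
\item[(2)] If $0\ne a\in U_f$, $b\in H^1(X)$ and $a\cup b=0$, then $b\in U_f$.
\item[(3)] If $f'$ is a pencil with $U_f\cap U_{f'}\ne0$, then $f'=f$.
\end{itemize}
\end{lem}

\begin{proof}
We claim that the form $\omega(b,b')=(\phi_f,bb')$ on $H^1(X)$ has radical $U_f$. The radical clearly contains $U_f$. A general fibre of $f$ is irreducible. By Bertini's theorem~\cite[I.6]{Jou83}, the class $\phi_f\eta^{d-2}$ is therefore a positive multiple of the class of an integral curve $C$. By Lemma~\ref{lem:curve} the radical of $\omega$ is $H^1(\Alb X/A_C)$. Let $D$ be the pullback to $X$ of an ample class on $\Alb X/A_C$. Then $(D,\phi_f)=0$, so $D\in\R\phi_f$ by~\eqref{eq:hodge}. Hence $X\to\Alb X/A_C$ contracts the fibres of $f$ and factors through $B$. The claim follows.

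Let $P$ be a complement to $U_f$ in $H^1(X)$. For $a,a'\in H^1(B)$ and $b,b'\in P$ we have
\[
(f^*a\cup b,\ f^*a'\cup b')=-\omega(b,b')\int_B a\cup a',\qquad (\phi_f,\ f^*a'\cup b')=0.
\]
The first expression is a non-degenerate form on $U_f\otimes P$. So the cup-product $U_f\otimes P\to H^2(X)/\QQl\phi_f$ is injective. This gives (1), and also (2), because $U_f\cup U_f=\QQl\phi_f$.

For (3), take $0\ne a\in U_f\cap U_{f'}$ and $a'\in U_f$ with $aa'=\phi_f$. As $a\phi_{f'}=0$ we get $(\phi_f,\phi_{f'})=0$, and \eqref{eq:hodge} applies.
\end{proof}

\subsection{Covers and specialization}

\begin{lem}\label{lem:linear}
There is a constant $C_X>0$ such that $b_1(Y)\le C_XN$ and $b_2(Y)\le C_XN$ for every connected finite \'etale cover $Y\to X$ of degree $N$.
\end{lem}

\begin{proof}
Choose a smooth curve and a smooth surface $Z\subset S\subset X$ which are complete intersections of ample divisors. By the weak Lefschetz theorem their preimages $Z_Y$ and $S_Y$ are connected, $b_1(Y)=b_1(S_Y)\le b_1(Z_Y)$, and $b_2(Y)\le b_2(S_Y)$. Now use $e(Z_Y)=Ne(Z)$ and $e(S_Y)=Ne(S)$.
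\end{proof}

We can spread $X$ out over a finitely generated $\F_p$-algebra and specialize it to a smooth projective variety over $\overline\F_p$. This changes neither the cohomology ring nor the maximal pro-$\ell$ quotient of the fundamental group.

\section{The Castelnuovo--de Franchis theorem}\label{sec:cdf}

\noindent
Here we prove Theorem~\ref{thm:cdf}. Let $\pi=T_\ell(\Alb X)$. This is the largest torsion free abelian pro-$\ell$ quotient of $\pi_1(X)$, and $H^1(X)=\Hom(\pi,\QQl)$. The group $\sG=\Hom_{\rm cont}(\pi,\QQl^\times)\subset\Char(X)$ is the maximal spectrum of the noetherian Jacobson ring $\mathfrak R=\Z_\ell\llbracket\pi\rrbracket\otimes\QQl$, and we give it the Zariski topology. For a saturated submodule $W\subset\pi$ let $\sH_W\subset\sG$ be the group of characters which are trivial on $W$. It is closed and irreducible, and its torsion points are dense \cite[Lem.~3.1]{EK21}. We use the following case of \cite[Thm.~1.3]{EK21}.

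\begin{thm}[Esnault--Kerz]\label{thm:EK}
For every torsion character $s\in\Char(X)$, the set $(s^{-1}\Sigma)\cap\sG$ is a finite union of translates of subgroups $\sH_W$ by torsion points of $\sG$.
\end{thm}

\subsection{From cup-products to the jumping locus}

The next lemma is an $\ell$-adic form of one inclusion in the tangent cone theorem of~\cite{DPS09}.

\begin{lem}\label{lem:res}
Let $a,b\in H^1(X)$ be linearly independent with $a\cup b=0$. Then $\Sigma\cap\sG$ has an irreducible component $\sH_W$ with $a|_W=0$.
\end{lem}

\begin{proof}
Choose a finite extension $E$ of $\Q_\ell$ over which $a$ and $b$ are defined. Let $H_i$ be the dual of $H^i(X,\Q_\ell)$. Pridham \cite[Sec.~2.2]{Pri09} shows that the $\Q_\ell$-Malcev Lie algebra of $\pi_1(X)$ is the free pro-nilpotent Lie algebra on $H_1$ modulo the closed ideal generated by the image of $H_2\to\bigwedge^2H_1$. The isomorphism induces the identity on $H_1$. He works over $\overline\F_p$, and the general case follows by specialization.

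As $a\cup b=0$, the map
\[
v\mapsto\begin{pmatrix}t\,a(v)&b(v)\\0&0\end{pmatrix},\qquad v\in H_1,
\]
respects these relations. It takes values in a pro-nilpotent Lie algebra of matrices over $E\llbracket t\rrbracket$, in which commutators have zero diagonal and are divisible by $t$. Exponentiating, we obtain a representation
\[
\begin{pmatrix}\chi&z\\0&1\end{pmatrix}\colon\pi_1(X)\to{\rm GL}_2(E\llbracket t\rrbracket),\qquad \chi=\exp(ta),\quad z\equiv b \bmod t,
\]
which is continuous modulo each power of $t$.

Put $E_n=E[t]/(t^n)$ for $n\ge2$. The function $z$ is a cocycle with values in $E_n(\chi)$, and its class is not killed by $t^{n-1}$. Indeed, if $t^{n-1}z=(\chi-1)u$ with $u\in E_n$, then $u$ is divisible by $t^{n-2}$ since $a\neq 0$, and $b$ is a multiple of $a$. Hence
\begin{equation}\label{eq:length}
\dim_E H^1(X,E_n(\chi))\ge n.
\end{equation}

Let $R=\sO_E\llbracket\pi\rrbracket$. By \cite[Prop.~4.1]{EK21} there is a bounded complex $K$ of finite free $R$-modules such that, for each quotient ring $R'$ of $R$, the complex $K\otimes_RR'$ computes the cohomology of the tautological rank one $R'$-local system. The character $\chi$ defines a homomorphism $R\to E\llbracket t\rrbracket$, and the image of $R$ in $E_n$ spans $E_n$ over $E$. So $K\otimes_RE_n$ computes $H^*(X,E_n(\chi))$. By~\eqref{eq:length} the module $H^1(K\otimes_RE\llbracket t\rrbracket)$ is not torsion.

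Let $\mathfrak p$ be the kernel of $\mathfrak R\to\QQl\llbracket t\rrbracket$. By semicontinuity, all maximal ideals containing $\mathfrak p$ belong to $\Sigma$. They form an irreducible closed set containing the trivial character. By Theorem~\ref{thm:EK} this set lies in a component of $\Sigma\cap\sG$ of the form $\sH_W$. Since $\mathfrak R$ is Jacobson, $[w]-1\in\mathfrak p$ for all $w\in W$. Thus $\exp(t\,a(w))=1$ and $a(w)=0$.
\end{proof}

\subsection{Small isogenies}

Let $A\ne0$ be an abelian variety with ample class $\theta$, and let $W\subset T=T_\ell A$ be a saturated submodule. Let $p_n\colon A_n\to A$ be the \'etale isogeny with $T_\ell A_n=W+\ell^nT$.

\begin{lem}\label{lem:small}
Assume that $W\otimes\Q_\ell$ is the kernel of an element $w\in\End(A)\otimes\Q_\ell$, and that $W$ does not contain the Tate module of a non-zero abelian subvariety. Then for $\epsilon>0$ and all $n\gg0$ there is an isogeny $\psi\colon A_n\to A$ such that $\epsilon\,p_n^*\theta-\psi^*\theta$ is ample.
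\end{lem}

\begin{proof}
Put $\sO=\End(A)$. We claim that the group
\[
I=\{u\in\sO[1/\ell]\mid uW\subset T\}\supset\sO
\]
is dense in $\sO\otimes\R$. If not, a non-trivial character of the torus $(\sO\otimes\R)/\sO$ vanishes on $I$. So there is a non-zero linear form $\mu\colon\sO\otimes\Q\to\Q$ with $\mu(I)\subset\Z$.

For $x\in\sO\otimes\Q_\ell$ write $xw=u+u'$ with $u\in\sO[1/\ell]$ and $u'\in\sO\otimes\Z_\ell$. Then $uW=u'W\subset T$, so $u\in I$ and $\mu(xw)\in\Z_\ell$. As $x$ is arbitrary, $\mu(xw)=0$. The trace form of the semisimple algebra $\sO\otimes\Q$ acting on $T\otimes\Q_\ell$ is rational and non-degenerate. So $\mu(u)=\tr(uv)$ for some non-zero $v\in\sO\otimes\Q$, and $\tr(xwv)=0$ for all $x$. Hence $wv=0$. Then the Tate module of the image of $v$ lies in $W$, a contradiction. This proves the claim.

The invertible $u\in\sO\otimes\R$ for which $\epsilon\theta-u^*\theta$ is ample form a non-empty open set. Choose such a $u$ in $I$. For $n\gg0$ we have $u(W+\ell^nT)\subset T$, so $\psi=u\circ p_n$ is a homomorphism. It has the required property.
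\end{proof}

\subsection{Proof of Theorem~\ref{thm:cdf}}

Small divisors on covers pulled back from abelian varieties go back to Pardini~\cite{Par05}, and they are used to bound Betti numbers in~\cite{RS26}. Lemma~\ref{lem:small} makes them available in the tower defined by $W$.

\begin{prop}\label{prop:abelian}
Let $\sH_W$ be an irreducible component of $\Sigma\cap\sG$ with $W\ne\pi$. Then there is a pencil $f$ such that $U_f$ contains every $a\in H^1(X)$ with $a|_W=0$.
\end{prop}

\begin{proof}
Let $A'\subset\Alb X$ be the largest abelian subvariety with $T_\ell A'\subset W$. Put $A=\Alb X/A'\ne0$, and let $h\colon X\to A$ be the induced map. It suffices to show that $h(X)$ is a curve, since the Stein factorization of $h$ is then the pencil we want.

Let $\overline W$ be the image of $W$ in $T_\ell A$. We check that Lemma~\ref{lem:small} applies to it. The second hypothesis holds by the choice of $A'$. For the first, descend $X$, $h$ and the endomorphisms of $A$ to a finitely generated field. Its Galois group permutes the components of $\Sigma\cap\sG$, so an open subgroup stabilizes $\overline W$. By the theorem of Tate, Zarhin and Mori (\cite{Tat66}, \cite[Ch.~XII]{MB85}), this subgroup acts semisimply on $T_\ell A\otimes\Q_\ell$, with commutant $\End(A)\otimes\Q_\ell$. So the commutant contains a projector with kernel $\overline W\otimes\Q_\ell$.

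The cover $X_n=X\times_AA_n$ is connected, with Galois group $\pi/(W+\ell^n\pi)$ of order $N_n\to\infty$. Every character of this group lies in $\Sigma$. Therefore
\begin{equation}\label{eq:lower}
b_1(X_n)\ge N_n.
\end{equation}

Suppose that $\dim h(X)\ge2$. Take $\theta$ very ample. Let $S\subset X$ be a smooth complete intersection surface. The nef class $L=h^*\theta|_S$ has $L^2>0$. Choose an ample class $H$ on $S$ with $H-K_S$ ample. The preimage $S_n\subset X_n$ of $S$ is connected and $b_1(S_n)=b_1(X_n)$.

Given $\epsilon>0$ and $n\gg 0$, let $\psi$ be as in Lemma~\ref{lem:small}. The composition $S_n\to A_n\xrightarrow{\psi}A$ has two-dimensional image. By \cite[I.6]{Jou83} the preimage of a general member of $|\theta|$ is a multiple $D=kC$ of an integral curve $C$, and $C^2>0$. By~\eqref{eq:hodge} no non-constant map from $S_n$ to an abelian variety contracts $C$. So $H^1(S_n)$ injects into $H^1(\tilde C)$ by Lemma~\ref{lem:curve}. Writing $H_n$ for the pullback of $H$, we obtain
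\begin{align*}
b_1(X_n)&\le 2+C^2+C\cdot K_{S_n}\le 2+D^2+D\cdot H_n\\
&\le 2+N_n\,(\epsilon^2L^2+\epsilon\,L\cdot H).
\end{align*}
For small $\epsilon$ and large $n$ this contradicts~\eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cdf}]
Take $0\ne a\in U$. By Lemma~\ref{lem:res} and Proposition~\ref{prop:abelian} there is a pencil $f$ with $a\in U_f$. By Lemma~\ref{lem:pencil} we have $U\subset U_f$, and $f$ is unique. As $U$ is isotropic in the symplectic space $H^1(B)$, we get $\dim U\le g(B)$.
\end{proof}

The Main Theorem uses Theorem~\ref{thm:cdf} only through the number
\[
m(X)=\max_{0\ne a\in H^1(X)}\dim\{b\in H^1(X)\mid a\cup b=0\}.
\]
If the annihilator of $a$ has dimension at least two, then $a$ lies in some $U_f$. The annihilator is then contained in $U_f$ by Lemma~\ref{lem:pencil}(2). Hence
\begin{equation}\label{eq:m}
m(X)\le\max\big(1,\,2g(X)\big).
\end{equation}

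\section{Hermitian forms with Lorentzian values}\label{sec:herm}

\noindent
This section is pure linear algebra. Let $\sN$ be a real vector space with a symmetric form $(\ ,\ )$ of signature $(1,\dim\sN-1)$. Let $\sC$ be one of the two closed halves of the cone $(x,x)\ge0$. We extend the form bilinearly to $\sN\otimes\C$.

Let $V$ be a complex vector space of dimension $n\ge2$. Let $\Phi\colon V\times V\to\sN\otimes\C$ be linear in the first and antilinear in the second variable. Put
\[
h_x(a,b)=(\Phi(a,b),x)\ \text{ for }x\in\sN,\qquad R(a,b,c,d)=(\Phi(a,b),\Phi(c,d)).
\]

\begin{prop}\label{prop:herm}
Assume that
\begin{itemize}
\item[(a)] $\Phi(a,a)\in\sC\setminus\{0\}$ for all $a\ne0$;
\item[(b)] $R(a,b,c,d)=-R(c,b,a,d)$ for all $a,b,c,d$;
\item[(c)] the form $h_\xi$ has rank $>n/2$ for every non-zero isotropic $\xi\in\sC$.
\end{itemize}
Then the sesquilinear form $(a\otimes c,\,b\otimes d)\mapsto R(a,b,c,d)$ on $V\otimes V$ has rank at least $n^{3/2}/6$.
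\end{prop}

By (a) the forms $h_x$ are Hermitian. They are positive semi-definite for $x\in\sC$, and definite for $x$ in the interior of $\sC$. By (b) the vectors $\Phi(a,a)$ are isotropic, so $\dim\sN\ge2$. We first choose a good scalar product on $V$, by a version of Hersch's centre of mass argument~\cite{Her70}.

\begin{lem}\label{lem:balance}
There is $\omega\in\sC$ with $(\omega,\omega)=1$ such that for all $x\in\omega^\perp$ the form $h_x$ has trace zero with respect to $h_\omega$.
\end{lem}

\begin{proof}
Fix a point $\omega_0$ on the hyperboloid $\mathbb H=\{\omega\in\sC\mid(\omega,\omega)=1\}$, and put $\delta(\omega)=\det h_\omega/\det h_{\omega_0}$. The condition of the lemma says that $\omega$ is a critical point of $\delta$ on $\mathbb H$. So it suffices to show that $\delta$ tends to infinity at infinity.

Every $\omega\in\mathbb H$ can be written as $e^{-t}\omega_0+\sinh(t)\,\xi$, where $t\ge0$ and $\xi$ is isotropic with $(\xi,\omega_0)=1$. These $\xi$ form a compact set. Let $\mu_1\ge\dots\ge\mu_n\ge0$ be the eigenvalues of $h_\xi$ with respect to $h_{\omega_0}$, and put $k=\lfloor n/2\rfloor+1$. By (c) and compactness, $\mu_k\ge\mu$ for some $\mu>0$ independent of $\xi$. Thus
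\[
\delta(\omega)=\prod_i(e^{-t}+\mu_i\sinh t)\ge(\mu\sinh t)^k\,e^{-(n-k)t}.
\]
The right side tends to infinity with $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:herm}]
Take $\omega$ as in Lemma~\ref{lem:balance} and write $\langle\ ,\ \rangle=h_\omega$. Choose an orthogonal basis $(x_k)$ of $\omega^\perp$ with $(x_k,x_k)=-1$. Define self-adjoint operators $A_k$ on $V$ by $h_{x_k}(a,b)=\langle A_ka,b\rangle$. Then $\tr A_k=0$ and
\begin{equation}\label{eq:R}
R(a,b,c,d)=\langle a,b\rangle\langle c,d\rangle-\sum_k\langle A_ka,b\rangle\langle A_kc,d\rangle.
\end{equation}
So we have to bound the rank of the self-adjoint operator $\mathsf R=1-\sum_kA_k\otimes A_k$ on $V\otimes V$.

Consider the following operators on $\End(V)$:
\[
\sS(Z)=\sum_kA_kZA_k,\qquad \sT(Z)=\sum_k\tr(A_kZ)\,A_k.
\]
The operator $\sT$ is positive semi-definite for the Hilbert--Schmidt product and kills the identity. Let $\lambda_1,\dots,\lambda_{n^2-1}\ge0$ be its eigenvalues on the operators of trace zero, and put $s_j=\sum_i\lambda_i^j$. Then
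\begin{equation}\label{eq:traces}
\tr\mathsf R=n^2,\qquad \tr\mathsf R^2=n^2+\sum_{j,k}\tr(A_jA_k)^2=n^2+s_2.
\end{equation}

For the rank one operator $Z=\langle\,\cdot\,,b\rangle\,c$, formula~\eqref{eq:R} gives
\begin{align*}
R(a,b,c,d)&=\big\langle(Z-\sS(Z))\,a,\,d\big\rangle,\\
R(c,b,a,d)&=\big\langle(\tr(Z)\cdot1-\sT(Z))\,a,\,d\big\rangle.
\end{align*}
Hence (b) implies that for all $Z$
\[
\sS(Z)=Z+\tr(Z)\cdot1-\sT(Z).
\]
The eigenvalues of $\sS$ are therefore $n+1$ and the numbers $1-\lambda_i$.

On the other hand, the map $Z\mapsto BZB'$ has trace $\tr B\cdot\tr B'$. It follows that
\[
\tr\sS=\sum_k(\tr A_k)^2=0,\qquad \tr\sS^3=\sum_{i,j,k}|\tr(A_iA_jA_k)|^2\ge0.
\]
The first relation gives $s_1=n^2+n$. The second one, which resembles the Krein conditions for strongly regular graphs, gives
\[
s_3\le(n+1)^3+(n^2-1)-3s_1+3s_2=ns_1+3s_2.
\]
Since $s_2^2\le s_1s_3$, the ratio $y=s_2/s_1$ satisfies $y^2\le n+3y$. So $y\le3+\sqrt n$. By~\eqref{eq:traces},
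\[
\tr\mathsf R^2\le n^2+(n^2+n)(3+\sqrt n)\le6n^{5/2}.
\]
By the Cauchy--Schwarz inequality, the rank of $\mathsf R$ is at least $(\tr\mathsf R)^2/\tr\mathsf R^2\ge n^{3/2}/6$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\noindent
In Sections~\ref{ss:large} and~\ref{ss:weil} we assume $F=\overline\F_p$. We descend $X$, one of its points and all endomorphisms of $A=\Alb X$ to a finite field $\F_q$. Frobenius acts semisimply on $H^1(X)$, with commutant $\End(A)\otimes\QQl$, by~\cite{Tat66}. Let
\[
H^1(X)=\bigoplus_{\alpha\in\Omega}V_\alpha,\qquad n_\alpha=\dim V_\alpha,
\]
be the decomposition into eigenspaces. After replacing $q$ by a power, we may assume that \emph{the multiplicative group generated by $\Omega$ is torsion free}. Recall that we identify $\QQl$ with $\C$.

\subsection{Large eigenspaces}\label{ss:large}

The following lemma is a substitute for complex conjugation of one-forms.

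\begin{lem}\label{lem:star}
For $\alpha\in\Omega$ there is an injective antilinear map $V_\alpha\to H^1(X)$, $b\mapsto b^\star$, with the following properties. For $a,b\in V_\alpha$ the class $a\cup b^\star$ lies in $\sN\otimes\C$, and for $a\ne0$ the class $a\cup a^\star$ lies in $\sC\setminus\{0\}$.
\end{lem}

\begin{proof}
Let $\theta=\sum_ix_i\wedge y_i\in H^2(A)=\bigwedge^2H^1(X)$ be an ample class. For $u,v\in\End(A)$ put
\[
\Theta(u,v)=\tfrac12\big((u+v)^*\theta-u^*\theta-v^*\theta\big)
=\tfrac12\sum_i(u^*x_i\wedge v^*y_i+v^*x_i\wedge u^*y_i).
\]
Extend $\Theta$ to a $\C$-bilinear map from $\End(A)\otimes\C$ to $\NS(A)\otimes\C$. For $u=u_1+\sqrt{-1}\,u_2$ with $u_1,u_2\in\End(A)\otimes\R$, the class $\Theta(u,\bar u)=u_1^*\theta+u_2^*\theta$ is real and nef.

If $u\ne0$, the pullback of this class to $X$ is non-zero. Indeed, a smooth complete intersection curve $C\subset X$ generates $A$. So the rational quadratic form $v\mapsto\deg(v^*\theta|_C)$ is positive on $\End(A)\setminus\{0\}$, hence positive definite on $\End(A)\otimes\R$.

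Fix a non-zero linear form $\mu$ on $H^1(X)$ which vanishes on all eigenspaces other than $V_\alpha$. For $a\in V_\alpha$ the map $x\mapsto\mu(x)a$ commutes with Frobenius. So it equals $u_a^*$ for a unique $u_a\in\End(A)\otimes\C$. For any $v$ we have
\[
\Theta(u_a,v)=a\wedge v^*\theta_\mu,\qquad\text{where }\ \theta_\mu=\tfrac12\sum_i\big(\mu(x_i)y_i-\mu(y_i)x_i\big).
\]
Put $b^\star=(\overline{u_b})^*\theta_\mu$. Then $a\cup b^\star$ is the pullback of $\Theta(u_a,\overline{u_b})$ to $X$. This gives both properties, and the second one implies injectivity.
\end{proof}

\begin{prop}\label{prop:large}
If $n_\alpha>2m(X)+2$, then the products of two elements of $V_\alpha$ span a subspace of $H^2(X)$ of dimension at least $n_\alpha^{3/2}/6$.
\end{prop}

\begin{proof}
We apply Proposition~\ref{prop:herm} to $V=V_\alpha$ and $\Phi(a,b)=a\cup b^\star$. Condition (a) is Lemma~\ref{lem:star}. We have $R(a,b,c,d)=-(a\cup c,\ b^\star\cup d^\star)$. This gives (b), and it shows that the rank of $R$ is at most the dimension of the span in question.

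For (c), let $\xi\in\sC$ be non-zero and isotropic, and let $V'$ be the kernel of $h_\xi$. By~\eqref{eq:hodge} we have $\Phi(a,a)\in\R\xi$ for $a\in V'$. By polarization, $a\cup b^\star\in\C\xi$ for all $a,b\in V'$. So a non-zero $a\in V'$ annihilates a subspace of $(V')^\star$ of codimension at most one. Therefore $\dim V'\le m(X)+1<n_\alpha/2$.
\end{proof}

\subsection{Small eigenspaces}\label{ss:weil}

For an integer $k\ge1$ put $\Omega_k=\{\alpha\in\Omega\mid n_\alpha\le k\}$. Let $\Gamma$ be the multiplicative group generated by $\Omega_k$.

\begin{lem}\label{lem:weil}
If $\Gamma$ has rank at most $s$, then $|\Omega_k|\le(3^{s^2}k+1)^{2s}$.
\end{lem}

\begin{proof}
The characteristic polynomial of Frobenius has rational coefficients, so $\Omega_k$ is stable under Galois conjugation. The Galois group of $K=\Q(\Omega_k)$ acts faithfully on the lattice $\Gamma$. A finite subgroup of ${\rm GL}_s(\Z)$ injects into ${\rm GL}_s(\F_3)$. Hence $[K:\Q]\le3^{s^2}$.

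Let $\alpha\in\Omega_k$, and let $v$ be a valuation of $K$ above $p$. By \cite[Thm.~1]{Tat69}, the endomorphism algebra of the simple factor of $A$ attached to $\alpha$ is a division algebra with centre $\Q(\alpha)$, and its invariant at $v$ is
\[
\frac{v(\alpha)}{v(q)}\,[\Q(\alpha)_v:\Q_p]\ \bmod\Z.
\]
The index of this algebra is the multiplicity of $\alpha$ in that factor, so it divides $n_\alpha$. Thus $v(\alpha)/v(q)$ is a fraction in $[0,1]$ with denominator at most $3^{s^2}k$. There are at most $(3^{s^2}k+1)^2$ such fractions.

An element $\gamma\in\Gamma$ is a unit away from $p$, and all its complex absolute values are equal. If $v(\gamma)=0$ for all $v$ above $p$, these absolute values are $1$. Then $\gamma$ is a root of unity by Kronecker's theorem, and so $\gamma=1$. Hence the valuations above $p$ separate the elements of $\Gamma$, and at most $s$ of them suffice to do so. The bound follows.
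\end{proof}

\subsection{End of the proof}

The field $F$ is again arbitrary.

\begin{prop}\label{prop:core}
There is an absolute constant $c_0$ with the following property. If $t\ge1$ is an integer, $b_1(X)>0$, $m(X)\le t$ and $r(X)\le t\,b_1(X)$, then $\log b_1(X)\le c_0t^9$.
\end{prop}

\begin{proof}
The statement involves only the cohomology ring, so we may specialize to $\overline\F_p$ and use the notation above. Write $b_1$ and $r$ for $b_1(X)$ and $r(X)$. Put $k=144t^2\ge2m(X)+2$.

Products of two elements of $V_\alpha$ have Frobenius eigenvalue $\alpha^2$, and these eigenvalues are distinct for distinct $\alpha$. By Proposition~\ref{prop:large},
\[
2t\sum_{n_\alpha>k}n_\alpha\ \le\ \sum_{n_\alpha>k}n_\alpha^{3/2}/6\ \le\ r\ \le\ t\,b_1.
\]
So the eigenspaces with $\alpha\in\Omega_k$ make up at least half of $H^1(X)$, and
\begin{equation}\label{eq:half}
b_1\le2k\,|\Omega_k|.
\end{equation}

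Choose a non-zero vector $a_\alpha\in V_\alpha$ for each $\alpha\in\Omega_k$. These vectors are linearly independent. So for given $\alpha$ there are at most $t$ elements $\alpha'$ with $a_\alpha\cup a_{\alpha'}=0$. For every other $\alpha'$, the product $\alpha\alpha'$ is an eigenvalue of Frobenius on the image of the cup-product. Using~\eqref{eq:half} we find
\[
|\Omega_k\cdot\Omega_k|\le r+t\,|\Omega_k|\le t(2k+1)\,|\Omega_k|.
\]

Freiman's lemma \cite[Lem.~5.13]{TV06} says that a finite subset $M$ of a real vector space, whose affine span has dimension $j$, satisfies
\[
|M+M|\ge(j+1)|M|-j(j+1)/2.
\]
As $|M|\ge j+1$, the right side is at least $(j+1)|M|/2$. Apply this to $\Omega_k\subset\Gamma\otimes\R$. We see that $\Gamma$ has rank at most $s=2t(2k+1)\le578\,t^3$. Now \eqref{eq:half} and Lemma~\ref{lem:weil} give $b_1\le2k(3^{s^2}k+1)^{2s}$, which proves the proposition.
\end{proof}

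\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $g=g(X)$. We may assume $b_1>2g$. Put $\tau=r/(b_1-2g)$. If $g\ge1$, then $\tau\ge2g$ by Lemma~\ref{lem:pencil}(1). If $g=0$, then $m(X)=1$ by~\eqref{eq:m}. In this case $r\ge b_1-1$, and $\tau\ge1/2$ as $b_1$ is even.

In both cases the integer $t=\lceil\tau\rceil$ satisfies $t\le2\tau$ and $r\le t\,b_1$, and also $m(X)\le t$ by~\eqref{eq:m}. Proposition~\ref{prop:core} gives $\log b_1\le c_0(2\tau)^9$, as required.
\end{proof}

\begin{cor}\label{cor:covers}
There is a constant $C'_X$ such that every connected finite \'etale cover $Y\to X$ of degree $N\ge2$ satisfies
\[
b_1(Y)-2g(Y)\le C'_X\,N/(\log N)^{1/9}.
\]
\end{cor}

\begin{proof}
This is clear if $b_1(Y)\le\sqrt N$. Otherwise combine Theorem~\ref{thm:main} for $Y$ with Lemma~\ref{lem:linear}.
\end{proof}

\section{Towers and the jumping locus}\label{sec:appl}

\subsection{Pencils on Galois covers}

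For a pencil $f\colon X\to B$ and $x\in B(F)$, let $\mu_x$ be the greatest common divisor of the multiplicities of the components of $f^{-1}(x)$. The field $F(B)$ is algebraically closed in $F(X)$, so it is not contained in $F(X)^p$. Hence $f$ is smooth on a dense open subset of $X$, and $\mu_x=1$ for almost all $x$.

\begin{lem}\label{lem:galois}
Let $Y\to X$ be a connected finite \'etale Galois cover with group $\Gamma$.
\begin{itemize}
\item[(1)] Let $f\colon X\to B$ be a pencil, and let $Y\to B'\to B$ be the Stein factorization. Then $\Gamma$ acts on $B'$, and $Y/H\to B'/H$ is a pencil for each subgroup $H\subset\Gamma$. In particular $B'/\Gamma=B$. The ramification index of $B'\to B$ above $x$ divides $\mu_x$.
\item[(2)] If $4g(Y)>b_1(Y)$, then $Y$ has a unique pencil of genus $g(Y)$, and it arises as in {\rm(1)}.
\end{itemize}
\end{lem}

\begin{proof}
Let $h\colon Y\to B'$ be a $\Gamma$-equivariant pencil. Taking $H$-invariants in $h_*\sO_Y=\sO_{B'}$ shows that $Y/H\to B'/H$ is a pencil. In (1), the pullback to $Y$ of the divisor $f^{-1}(x)$ is divisible by the ramification index. As $Y\to X$ is \'etale, so is $f^{-1}(x)$.

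In (2), the subspaces of $H^1(Y)$ attached to two pencils of genus $g(Y)$ have non-zero intersection. So the pencils agree by Lemma~\ref{lem:pencil}(3). The unique such pencil is $\Gamma$-equivariant, and it descends to $X$ by the first step.
\end{proof}

\subsection{Proof of Gromov's alternative}

We use the notation of Section~\ref{ss:towers}. By Lemmas~\ref{lem:pencil}(1) and~\ref{lem:linear}, any pencil on $X_n$ of genus $g\ge1$ satisfies
\begin{equation}\label{eq:defect}
0\le b_1(X_n)-2g\le C_XN_n/(2g).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Suppose that the tower is induced from level $n$ on, with $g(B_n)\ge2$. Then $(2g(B_m)-2)/N_m$ is a positive constant $\beta$ for $m\ge n$, and \eqref{eq:defect} gives $b_1(X_m)=\beta N_m+O(1)$.

Conversely, suppose that $b_1(X_n)/N_n$ does not tend to zero. By Corollary~\ref{cor:covers} there are $\delta>0$ and an infinite set $J$ such that $g(X_n)\ge\delta N_n$ for $n\in J$. Choose $n_0\in J$ with $g(X_{n_0})\ge C_X/\delta$, and remove the smaller elements from $J$. By~\eqref{eq:defect} we have $4g(X_{n_0})>b_1(X_{n_0})$. So Lemma~\ref{lem:galois}(2) yields a pencil $f\colon X\to B$ with $g(B_{n_0})=g(X_{n_0})$.

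For $n\in J$ we have $g(B_n)\ge g(B_{n_0})\ge C_X/\delta$. Applying \eqref{eq:defect} to $X_n\to B_n$ we get
\[
2g(B_n)\ge b_1(X_n)-\delta N_n/2\ge\delta N_n.
\]
Let $K_n\subset G_n$ be the kernel of the action on $B_n$. Then $X_n/K_n\to B_n$ is a pencil, so
\[
\delta N_n\le b_1(X_n/K_n)\le C_XN_n/|K_n|.
\]
Thus $|K_n|\le C_X/\delta$ for $n\in J$.

For $x\in B(F)$ and any $n$, let $i_n(x)$ be the order of the stabilizer $I_y\subset G_n$ of a point $y\in B_n$ above $x$. It is the product of $|K_n|$ and the ramification index. By Lemma~\ref{lem:galois}(1) we have $i_n(x)\le|K_n|\,\mu_x$, and $i_n(x)=|K_n|$ if $\mu_x=1$.

Let $m\ge n$, and let $y'\in B_m$ lie above $y\in B_n$. The group $\Gal(X_m/X_n)$ acts transitively on the points above $y$. So $I_{y'}\to I_y$ is surjective. Each sequence $(i_n(x))_n$ is therefore non-decreasing, and it is bounded because it is bounded on $J$. Only finitely many different sequences occur as $x$ varies. So they are all constant from some level $n$ on, and we may assume $g(B_n)\ge2$.

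For this $n$ and all $m\ge n$ the maps $I_{y'}\to I_y$ are injective. This means that $\Gal(X_m/X_n)$ acts freely on $B_m$. Hence $B_m\to B_n$ is an \'etale torsor under this group. The map $X_m\to X_n\times_{B_n}B_m$ is a morphism of torsors, so it is an isomorphism.

Finally, for a compatible system of points $y_m\in B_m$, the group $\varprojlim I_{y_m}$ is a finite subgroup of $G$ which surjects onto each $I_{y_m}$. If $G$ is torsion free, all stabilizers are therefore trivial, and $n=0$ works. In that case $g(B)\ge2$, since $B$ has an \'etale cover of genus at least two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sb}]
The group $G$ is finitely generated and infinite. Choose a chain of open normal subgroups with trivial intersection, and let $(X_n)$ be the corresponding tower. By the Reidemeister--Schreier formula, a subgroup of index $N_n$ has a presentation with $1+N_n(k-1)$ generators and at most $N_n(k-2)$ relations. So $\pi_1(X_n)$ surjects onto $\Z_\lambda^{N_n+1}$.

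The abelianization of $\pi_1(X_n)$ is an extension of the full Tate module of $\Alb X_n$ by a finite group~\cite[Lem.~5]{KL81}. Hence $b_1(X_n)\ge N_n+1$, also when $\lambda=p$. By Theorem~\ref{thm:tower} the tower is induced from level $0$ on by a pencil of genus at least two. This is the first assertion.

The map $f_*$ on fundamental groups is surjective for every pencil. So the remaining assertions reduce to the case of a curve $B$. The largest rank of a free pro-$\ell$ quotient of $\pi_1(B)$ is $g(B)$: the usual presentation provides such a quotient, and $H^1$ of a free quotient is isotropic. The maximal pro-$p$ quotient of $\pi_1(B)$ is free of rank equal to the $p$-rank, by Shafarevich's theorem.
\end{proof}

\subsection{Proof of Beauville's theorem}

The point is that the Galois conjugates of a torsion character in $\Sigma$ produce more cohomology than Corollary~\ref{cor:covers} allows without a pencil.

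\begin{proof}[Proof of Theorem~\ref{thm:jump}]
\emph{Step 1: a character in $\Sigma$ of large finite order lies in a coset contained in $\Sigma$.}

Let $\chi\in\Sigma$ have order $N$. Let $Y\to X$ be the corresponding cyclic cover, with group $\Gamma$. Automorphisms of an abelian variety have integral traces, so the character of $\Gamma$ on $H^1(Y)$ is rational. Hence all $\varphi(N)$ faithful characters of $\Gamma$ occur in $H^1(Y)$.

Now $\varphi(N)$ is at least a constant times $N/\log\log N$. By Corollary~\ref{cor:covers} there is $N_0$, depending only on $X$, such that for $N\ge N_0$
\[
b_1(Y)-2g(Y)<\varphi(N)/2\le b_1(Y)/2\quad\text{and}\quad g(Y)\ge2.
\]
Assume $N\ge N_0$. By Lemma~\ref{lem:galois}(2), the pencil $h\colon Y\to B'$ of genus $g'=g(Y)$ descends to a pencil $f\colon X\to B$. The representation $H^1(Y)/U_h$ has rational character and dimension less than $\varphi(N)$. So it contains no faithful character. Therefore $\Gamma$ acts faithfully on $B'$, and all its faithful characters occur in $H^1(B')$.

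The sheaf $f_*\sL_\chi$ is the corresponding isotypic summand of the direct image of $\QQl$ under $B'\to B$. So $H^1(B,f_*\sL_\chi)\ne0$, while $H^0$ and $H^2$ vanish. Thus its Euler characteristic is negative. By the Grothendieck--Ogg--Shafarevich formula, the Euler characteristic does not change under twisting by a rank one local system $\sM$ on $B$. By the Leray spectral sequence,
\[
0\ne H^1(B,f_*\sL_\chi\otimes\sM)\subset H^1(X,\sL_\chi\otimes f^*\sM).
\]
Hence $\chi\cdot f^*\Char(B)\subset\Sigma$.

\smallskip
\emph{Step 2: only finitely many cosets arise in Step 1.}

Fix an embedding $\Omega^1_X\hookrightarrow\sO_X(D)^{\oplus k}$ for some divisor $D$ and some $k$. The map $h^*\Omega^1_{B'}\to\Omega^1_Y$ is non-zero, and $\Omega^1_Y$ is the pullback of $\Omega^1_X$. So $D|_Y-h^*K_{B'}$ is linearly equivalent to an effective divisor. The pullback of $\phi_f$ to $Y$ is $N\phi_h$. Taking degrees, we get
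\[
(2g'-2)\,(\phi_f,\eta)\le N\,(D,\eta).
\]
An abelian group of automorphisms of a curve of genus $g'\ge2$ has order at most $4g'+4$, in any characteristic~\cite{Nak87}. So $N\le6(2g'-2)$ and $(\phi_f,\eta)\le6\,(D,\eta)$. The cone $\sC$ contains only finitely many integral classes of bounded degree. Hence only finitely many pencils $f$ occur.

Fix one of them and put $M=\prod_x\mu_x$. By Lemma~\ref{lem:galois}(1), $\chi^M$ is trivial on the inertia groups of $B'\to B$. So $\chi^M\in f^*\Char(B)$. As $\Char(B)$ is divisible, the coset of $\chi$ contains a character of order dividing $M$. There are only finitely many such characters.

\smallskip
\emph{Step 3: characters of infinite order.}

Let $\Sigma'\subset\Sigma$ be the union of the cosets found in Step 1 and of the finitely many elements of $\Sigma$ of order less than $N_0$. It has the required form, and it contains all torsion points of $\Sigma$.

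Every character of $\pi_1(X)$ lies in $s\sG$ for some torsion character $s$. A coset of $f^*\Char(B)$ is defined by prescribing the values of a character on the kernel of $f_*$. So $(s^{-1}\Sigma')\cap\sG$ is Zariski closed in $\sG$. It contains the torsion points of $(s^{-1}\Sigma)\cap\sG$, and these are dense in that set by Theorem~\ref{thm:EK}. Hence $\Sigma'=\Sigma$.
\end{proof}

\end{document}
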